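# Sampling of Operators with Unknown Spreading Support

Claude

*Autonomous unpublished manuscript*

**Abstract.** An operator whose Kohn–Nirenberg symbol is bandlimited to a known compact set of area less than one is determined by its response to a weighted delta train. We ask how large the set may be if it is unknown and noise is not to be amplified. This is the restricted isometry problem for finite Gabor systems. We prove that a random window on any abelian group of order $n$ has the restricted isometry property up to sparsity of order $n/\log^2 n$. The previous bound was $n/\log^4 n$, and we show that the exponent $2$ cannot be lowered in this generality. The proof rests on a chaos inequality for sums of arbitrary contractions, which also improves the bounds for partial random circulant matrices and subsampled orthonormal systems.

## 1 Introduction

For $M\subseteq\mathbb R^{2d}$, let $OPW(M)$ be the space of Hilbert–Schmidt operators

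$$Hf(x)=\iint \eta_H(t,\nu)\,e^{2\pi i\nu\cdot x}f(x-t)\,dt\,d\nu$$

whose spreading function $\eta_H\in L^2(\mathbb R^{2d})$ vanishes outside $M$. Write $\mu$ for Lebesgue measure. The basic theorem of operator sampling confirms predictions of Kailath [Kai62] and Bello [Bel69].

**Theorem 1.1** ([KP06, PW06, Pfa10]). *If $M\subseteq\mathbb R^2$ is compact and $\mu(M)<1$, there is a periodically weighted delta train $g$ with $\|Hg\|_{L^2}\asymp\|H\|_{HS}$ on $OPW(M)$. If $M$ is open and $\mu(M)>1$, no distribution $g$ has this property.*

In radar and communications the set $M$ is usually unknown, and one signal $g$ has to serve all candidates. Uniqueness then persists up to area $1/2$ [HB13, PW16]. These results, like Theorem 1.1, use windows whose time–frequency shifts are in general linear position [LPW05, Mal15]. General position gives no control of the constants, and hence none of the effect of noise.

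Here is a simple form of our result. Divide the rectangle $[0,L)\times[0,1)$, which has area $L$, into $L^2$ cells of size $1\times\frac1L$.

**Theorem 1.2.** *There is an absolute constant $c_0>0$ with the following property. For $L\ge2$ and $0<\delta<1$ there is an $L$-periodic sequence of signs $c_k$ such that*

$$(1-\delta)\|H\|_{HS}^2\le\Big\|H\sum_{k\in\mathbb Z}c_k\delta_k\Big\|_{L^2}^2\le(1+\delta)\|H\|_{HS}^2,\qquad H\in OPW(M),$$

*simultaneously for all unions of cells $M$ with $\mu(M)\le c_0\delta^2/\log^2L$.*

Theorem 1.2 is equivalent to a statement about matrices. The *restricted isometry constant* $\delta_s(\Phi)$ is the supremum of $\big|\|\Phi x\|^2-1\big|$ over unit vectors $x$ with at most $s$ nonzero entries. Let $G$ be an abelian group of order $n$. Put $\pi(k,\xi)c(j)=\xi(j)c(j-k)$ for $k\in G$ and $\xi\in\widehat G$. The *Gabor matrix* $\Phi_c$ of a window $c\in\mathbb C^G$ has the $n^2$ columns $n^{-1/2}\pi(k,\xi)c$.

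**Theorem 1.3.** *There are absolute constants $c_0,C_0>0$ such that the following hold.*

1. *Let $G$ be any abelian group of order $n\ge2$, and let $c$ have independent random signs or standard complex Gaussian entries. If $0<\delta<1$ and $s\le c_0\delta^2n/\log^2n$, then $\delta_s(\Phi_c)\le\delta$ with probability at least $1-e^{-\log^2n}$.*
2. *Let $G=\mathbb Z_2^d$ and let $c$ be Gaussian. If $s\ge C_0\,n/\log^2n$, then $\delta_s(\Phi_c)\ge1$ with probability tending to one as $d\to\infty$.*

Both theorems follow from Theorems 4.1 and 4.2 and Proposition 4.3 below.

The matrices $\Phi_c$ were proposed for identifying sparse operators in [PRT08]. A single fixed $s$-sparse operator can be recovered for $s$ of order $n/\log n$ [PR10]. Guarantees for all sparse operators at once proved harder. The restricted isometry property was obtained for $s$ of order $n^{2/3}$, up to logarithms, in [PRT13]. Krahmer, Mendelson and Rauhut [KMR14] reached order $n/\log^4n$, which is the best bound known to us.

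Our method uses nothing about time–frequency shifts except that they are contractions and orthogonal in the Hilbert–Schmidt sense. It therefore applies to the other classical structured matrices as well. The table lists sufficient numbers of rows $m$ for $N$ columns and fixed $\delta$.

| Matrix | Earlier bound | This paper |
|---|---|---|
| Gabor, $m=n$, $N=n^2$ | $s\log^2s\,\log^2n$ [KMR14] | $s\log^2n$ |
| Circulant, prescribed rows | $s\log^2s\,\log^2N$ [KMR14] | $s\log m\,\log(eN/s)$ |
| Bounded orthonormal system | $s\log^2s\,\log N$ [HR17] | $s\log m\,\log(eN/s)$ |

For circulant matrices with randomly chosen rows, the bound $s\log^2s\log N$ is in [HPX19]. Optimal recovery results for small $s$, which bypass restricted isometry, are in [MRW18].

The last line of the table continues [CT06, RV08, Bou14, HR17]. It matches the lower bound $s\log s\log(N/s)$ for Walsh matrices [BLLMR23], which holds when $s$ and $N/s$ exceed a power of $\log N$. This commutative case is easier than the other two and may have been obtained independently in recent work. We claim no priority for it.

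The proof has two main steps. First we approximate a sum of contractions at all scales at once. Maurey's sampling method [Pis81] pays a full logarithm at every scale. We instead sample from maximum entropy distributions and pay only the entropy lost between neighbouring scales, so that the costs telescope. Square-summable bounds of this type go back to Talagrand's ellipsoid theorem [Tal21] and van Handel's interpolation method [vH18]. Entropy is also used as a potential for covering problems in [DJR22].

Second, we split the range of the operator into orthogonal pieces, one for each size of singular value. This is a noncommutative version of the level set decompositions in [Bou14, HR17]. The pieces do not diagonalize the operator, so each needs a chaining argument of its own.

Section 2 collects the tools. Section 3 proves the chaos inequality and its consequences for general matrices. Section 4 treats Gabor matrices and operator sampling. Section 5 describes what remains open, in particular a gap for cyclic groups.

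## 2 Background

We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix. The vectors $\gamma,\gamma'$ are independent standard complex Gaussians. Markov's inequality is used in the form

$$\mathbb P\big(Y>e\|Y\|_{L^u}\big)\le e^{-u},\qquad u\ge1.\tag{1}$$

### 2.1 Subgaussian vectors

**Definition 2.1.** A random vector $c\in\mathbb C^n$ is *admissible* if its entries are independent and satisfy $\mathbb Ec_j=0$, $\mathbb E|c_j|^2=1$ and $\|c_j\|_{L^u}\le\kappa\sqrt u$ for all $u\ge1$.

Random signs, uniform phases and Gaussians are examples. The letter $C$ denotes constants that depend only on $\kappa$ and may change from line to line.

For bounded $S\subseteq\mathbb C^n$ let $w(S)=\mathbb E\sup_{v\in S}|\langle\gamma,v\rangle|$. Talagrand's majorizing measure theorem [Tal21] provides sets $S_k\subseteq S$ with $|S_k|\le2^{2^k}$ and

$$\sup_{v\in S}\sum_{k\ge0}2^{k/2}\operatorname{dist}(v,S_k)\le C\,w(S).\tag{2}$$

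Combined with the generic chaining bound [Dir15], it gives for admissible $c$ and $u\ge1$

$$\Big\|\sup_{v\in S}|\langle c,v\rangle|\Big\|_{L^u}\le C\Big(w(S)+\sqrt u\,\sup_{v\in S}\|v\|\Big).\tag{3}$$

The following reduction is taken from [KMR14]. For a bounded set $\mathcal V$ of matrices with $n$ columns, put

$$Z(c)=\sup_{V\in\mathcal V}\big|\|Vc\|^2-\|V\|_{HS}^2\big|,\qquad Z'(c,c')=\sup_{V\in\mathcal V}|\langle Vc,Vc'\rangle|.$$

**Lemma 2.2.** *If $c$ is admissible and $c'$ is an independent copy, then for $u\ge1$*

$$\|Z(c)\|_{L^u}\le C\big(\|Z'(c,c')\|_{L^u}+\|Z'(\gamma,\gamma')\|_{L^u}\big).$$

*Proof.* We may assume that $\mathcal V$ is finite. Split the quadratic form $\|Vc\|^2-\|V\|_{HS}^2$ into its off-diagonal and diagonal parts. By the decoupling inequality [FR13, Theorem 8.11], the first contributes at most $4\|Z'(c,c')\|_{L^u}$.

The second is $\sum_j(|c_j|^2-1)\|Ve_j\|^2$. Symmetrization replaces $|c_j|^2-1$ by $\sigma_j|c_j|^2$, with independent signs $\sigma_j$, at the cost of a factor $2$. The tails of $|c_j|^2$ are dominated by those of a multiple of the Laplace variable $\operatorname{Re}\gamma_j\overline{\gamma'_j}$. The comparison principle [LT91, Lemma 4.6] lets us pass to these variables at the cost of a factor $C$. Finally, with $\Sigma=\operatorname{diag}(\sigma_j)$,

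$$\sum_j\gamma_j\overline{\gamma_j'}\,\|Ve_j\|^2=\mathbb E_\sigma\langle V\Sigma\gamma,V\Sigma\gamma'\rangle .$$

Since $(\Sigma\gamma,\Sigma\gamma')$ has the law of $(\gamma,\gamma')$, Jensen's inequality completes the proof. ∎

### 2.2 Entropy and empirical approximation

For probability vectors $p,q$ on a finite set, let $\operatorname{Ent}(p)=-\sum p_\alpha\log p_\alpha$ and $\operatorname{KL}(p\|q)=\sum p_\alpha\log(p_\alpha/q_\alpha)$. Both parts of the next lemma are standard; see [Csi75] for the first.

**Lemma 2.3.**

1. *If $q$ maximizes the entropy on a compact convex set $\mathcal C$ of probability vectors, then $\operatorname{KL}(p\|q)\le\operatorname{Ent}(q)-\operatorname{Ent}(p)$ for all $p\in\mathcal C$.*
2. *If an event $E$ satisfies $p^{\otimes\tau}(E)\ge\frac12$, then $q^{\otimes\tau}(E)\ge\frac14e^{-2\tau\operatorname{KL}(p\|q)}$.*

*Proof.* 1. The right derivative of $t\mapsto\operatorname{Ent}((1-t)q+tp)$ at $0$ equals $-\sum(p_\alpha-q_\alpha)\log q_\alpha$, and it is nonpositive. Hence $-\sum p_\alpha\log q_\alpha\le\operatorname{Ent}(q)$.

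2. Relative entropy does not increase when we record only whether $E$ occurs. Therefore $\tau\operatorname{KL}(p\|q)\ge p^{\otimes\tau}(E)\log\big(1/q^{\otimes\tau}(E)\big)-\log2$. ∎

**Lemma 2.4** (Maurey's method). *Let $X_1,\dots,X_\tau$ be independent, identically distributed $m\times n$ matrices with $\|X_j\|\le2$. Then*

$$\mathbb E\Big\|\frac1\tau\sum_jX_j-\mathbb EX_1\Big\|\le C\sqrt{\frac{\log2m}{\tau}}.$$

*Proof.* Let $b=2\lceil\log2m\rceil$. Both $\sum X_jX_j^*$ and $\sum X_j^*X_j$ have norm at most $4\tau$ and trace at most $4\tau m$. Their square roots therefore have Schatten $b$-norm at most $2\sqrt\tau\,m^{1/b}\le C\sqrt\tau$. The noncommutative Khintchine inequality [LPP91] bounds $\mathbb E_\sigma\|\sum\sigma_jX_j\|$ by $C\sqrt b$ times the larger of these two norms. Symmetrization gives the claim. ∎

## 3 A chaos inequality for sums of contractions

Throughout this section, $U_1,\dots,U_N$ are $m\times n$ matrices with $\|U_\lambda\|\le1$, and $1\le s\le N$. Set

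$$V_x=\sum_\lambda x_\lambda U_\lambda,\qquad B_s=\{x\in\mathbb C^N:\|x\|_1\le1,\ \|x\|\le s^{-1/2}\},$$

$$a=\sqrt{\log(eN/s)},\qquad\Gamma=a\sqrt{\log2m}.$$

**Theorem 3.1.** *Let $c$ be admissible, $\mathcal T\subseteq B_s$, and $R=\sup_{x\in\mathcal T}\|V_x\|_{HS}$. For every $u\ge1$,*

$$\Big\|\sup_{x\in\mathcal T}\big|\|V_xc\|^2-\|V_x\|_{HS}^2\big|\Big\|_{L^u}\le C(\Gamma+\sqrt u)(R+\Gamma+\sqrt u).$$

The inequality of [KMR14] has the same shape, with Talagrand's functional $\gamma_2$ of $\{V_x\}$ in the operator norm in place of $\Gamma$. We avoid that functional. Theorem 3.1 is a consequence of the following decoupled estimate.

**Proposition 3.2.** *Let $c,c'$ be independent and admissible, and let*

$$Y=\sup_{x\in B_s}\frac{|\langle V_xc,V_xc'\rangle|}{\|V_xc'\|+\|V_x\|_{HS}+1}.$$

*Then $\|Y\|_{L^u}\le C(\Gamma+\sqrt u)$ for all $u\ge1$.*

### 3.1 Approximation at all scales

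Put $\epsilon_i=4^{-i}$ for $i\in\mathbb Z$. In the next lemma, $\ell(\omega)$ should be read as the length of a description of $\omega$. Applying Lemma 2.4 directly bounds each term of the sum in (4) by $C\log(2m)\log(2N)$. The point is that the whole sum is no larger.

**Lemma 3.3.** *There is a countable rooted tree whose nodes $\omega$ carry matrices $A(\omega)$ and numbers $\ell(\omega)\ge0$, with $\sum_{\omega\neq\mathrm{root}}e^{-\ell(\omega)}\le1$, such that the following holds. For each $x\in B_s$ there is a branch $\omega_1,\omega_2,\dots$, with $\omega_i$ of depth $i$, satisfying*

$$\|V_x-A(\omega_i)\|\le\epsilon_i\quad(i\ge1),\qquad\sum_{i\ge1}\epsilon_i^2\,\ell(\omega_i)\le C\,\Gamma^2.\tag{4}$$

*Proof.* Consider the $4N$ atoms $2\zeta U_\lambda$, where $\zeta^4=1$. For a probability vector $p$ on the atoms, let $\overline U(p)$ be its barycenter.

*Entropy profiles.* Let $x\in B_s$. Splitting real and imaginary parts by sign, write $x_\lambda=\sum_\zeta\zeta\,b_{\lambda,\zeta}$ with $b\ge0$, $\|b\|=\|x\|$ and $\|b\|_1\le\sqrt2$. Let $p$ be $b/2$ plus the multiple of the uniform distribution that makes the total mass one. The uniform distribution has barycenter zero, so $\overline U(p)=V_x$. Moreover,

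$$\|p\|\le\tfrac12s^{-1/2}+\tfrac12N^{-1/2}\le s^{-1/2},$$

so Jensen's inequality gives $\operatorname{Ent}(p)\ge-\log\|p\|^2\ge\log s$. Define

$$h_i(x)=\max\{\operatorname{Ent}(p):\|\overline U(p)-V_x\|\le\epsilon_i\},\qquad\Delta_i(x)=h_{i-2}(x)-h_{i+1}(x).$$

The sequence $h_i(x)$ is nonincreasing and lies between $\log s$ and $\log4N$. Hence $\Delta_i(x)\ge0$ and

$$\sum_{i\ge1}\Delta_i(x)\le3\log(4N/s)\le Ca^2.\tag{5}$$

By Lemma 2.4 and Markov's inequality, we can fix integers $\tau_i\le C\epsilon_i^{-2}\log2m$ such that, for every $p$, the mean of $\tau_i$ independent samples from $p$ lies within $\epsilon_{i+1}$ of $\overline U(p)$ with probability at least $\frac12$.

*The tree.* The root carries $A=0$ and $\ell=0$. Let $\omega$ be a node of depth $i-1$, and put

$$\mathcal C_\omega=\{p:\|\overline U(p)-A(\omega)\|\le2\epsilon_{i-1}\}.$$

If this set is empty, $\omega$ has no children. Otherwise let $q_\omega$ maximize the entropy on $\mathcal C_\omega$, and let $\nu_\omega$ be the law of the mean of $\tau_i$ independent samples from $q_\omega$.

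For each integer $k\ge2$, let $\mathcal S_{\omega,k}$ be the set of matrices $V$ such that the closed ball of radius $\epsilon_i/2$ about $V$ has $\nu_\omega$-measure at least $e^{-k}$. Choose a maximal subset $\mathcal N_{\omega,k}\subseteq\mathcal S_{\omega,k}$ with mutual distances greater than $\epsilon_i$. The corresponding balls are disjoint, so $|\mathcal N_{\omega,k}|\le e^k$. By maximality, every element of $\mathcal S_{\omega,k}$ is within $\epsilon_i$ of $\mathcal N_{\omega,k}$.

The children of $\omega$ are the pairs $(k,A)$ with $k\ge2$ and $A\in\mathcal N_{\omega,k}$. Such a child carries the matrix $A$ and the length $\ell(\omega)+2k$. Since $\sum_{k\ge2}e^ke^{-2k}<\frac12$, the sum of $e^{-\ell}$ over the nodes of depth $i$ is at most $2^{-i}$.

*The branch of $x$.* Start at the root, where $\|V_x\|\le1=\epsilon_0$. Suppose that $\omega=\omega_{i-1}$ satisfies $\|V_x-A(\omega)\|\le\epsilon_{i-1}$. Let $p$ attain the maximum defining $h_{i+1}(x)$. Then $p\in\mathcal C_\omega$.

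On the other hand, $\|\overline U(q_\omega)-V_x\|\le3\epsilon_{i-1}\le\epsilon_{i-2}$, so $\operatorname{Ent}(q_\omega)\le h_{i-2}(x)$. Part 1 of Lemma 2.3 now gives

$$\operatorname{KL}(p\|q_\omega)\le\Delta_i(x).$$

With probability at least $\frac12$, the mean of $\tau_i$ samples from $p$ lies within $2\epsilon_{i+1}=\epsilon_i/2$ of $V_x$. By part 2 of Lemma 2.3, $V_x\in\mathcal S_{\omega,k_i}$ for $k_i=\lceil2\tau_i\Delta_i(x)\rceil+2$. We take for $\omega_i$ a child $(k_i,A)$ with $\|V_x-A\|\le\epsilon_i$.

Finally, $\ell(\omega_i)=2(k_1+\dots+k_i)$, and (5) yields

$$\sum_i\epsilon_i^2\ell(\omega_i)\le3\sum_i\epsilon_i^2k_i\le C\log(2m)\sum_i\Delta_i(x)+C\le C\,\Gamma^2.\qquad∎$$

### 3.2 A single scale

**Lemma 3.4.** *Let $Q$ be a fixed orthogonal projection of rank $r$ on $\mathbb C^m$. Let $\epsilon>0$ and $u\ge1$, and let $c,c'$ be independent and admissible. With probability at least $1-2e^{-u}$, every $x\in B_s$ with $\|QV_x\|\le\epsilon$ satisfies*

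$$|\langle QV_xc,QV_xc'\rangle|\le C\,(a+\epsilon\sqrt u)\,\big(\|QV_xc'\|+\epsilon\sqrt r\big).$$

*Proof.* Let $\mathcal T=\{x\in B_s:\|QV_x\|\le\epsilon\}$, and define a random seminorm on $\mathbb C^m$ by

$$\phi_c(v)=\sup_{x\in\mathcal T}|\langle QV_xc,v\rangle|=\sup_{x\in\mathcal T}|\langle c,V_x^*Qv\rangle|.$$

It suffices to bound $\phi_c$ on the set $\mathcal W=\{QV_xc':x\in\mathcal T\}$.

*A fixed vector.* Let $\|v\|=1$. The variables $\xi_\lambda=\langle U_\lambda\gamma,Qv\rangle$ are complex Gaussians of variance at most one, so $\mathbb E(|\xi_\lambda|-a)_+^2\le e^{-a^2}$. Consequently,

$$\mathbb E\sup_{x\in B_s}\Big|\sum_\lambda x_\lambda\xi_\lambda\Big|\le a+s^{-1/2}\,\mathbb E\Big(\sum_\lambda(|\xi_\lambda|-a)_+^2\Big)^{1/2}\le a+\sqrt{N/s}\;e^{-a^2/2}\le2a.$$

Thus the set $\{V_x^*Qv:x\in\mathcal T\}$ has width at most $2a$ and radius at most $\epsilon$. By (3) and homogeneity,

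$$\|\phi_c(v)\|_{L^t}\le C\|v\|(a+\epsilon\sqrt t),\qquad v\in\mathbb C^m,\ t\ge1.\tag{6}$$

The same holds for $c'$.

*The width of $\mathcal W$.* We have $w(\mathcal W)=\mathbb E_\gamma\,\phi_{c'}(Q\gamma)$ and $\mathbb E\|Q\gamma\|\le\sqrt r$. Minkowski's inequality, (6) and (1) show that

$$w(\mathcal W)\le C\sqrt r\,(a+\epsilon\sqrt u)\tag{7}$$

with probability at least $1-e^{-u}$. From now on we condition on a value of $c'$ for which (7) holds.

*Chaining.* Choose sets $\mathcal W_k\subseteq\mathcal W$ as in (2). Let $k_0$ be the least integer with $2^{k_0}\ge u+a^2/\epsilon^2$. Put $\mathcal D_{k_0}=\mathcal W_{k_0}$, and $\mathcal D_k=\mathcal W_k-\mathcal W_{k-1}$ for $k>k_0$. Then $|\mathcal D_k|\le4^{2^k}$, and $a\le\epsilon2^{k/2}$ for $k\ge k_0$.

Apply (6) and (1) with $t=4\cdot2^k$. Outside an event of probability at most $\sum_{k\ge k_0}(4e^{-4})^{2^k}\le e^{-u}$, we have

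$$\phi_c(v)\le C\epsilon\,2^{k/2}\|v\|\qquad\text{for all }k\ge k_0,\ v\in\mathcal D_k.$$

Let $y\in\mathcal W$, and let $y_k$ be a nearest point of $\mathcal W_k$. By (2), $y_k\to y$. Therefore

$$
\begin{aligned}
\phi_c(y)&\le\phi_c(y_{k_0})+\sum_{k>k_0}\phi_c(y_k-y_{k-1})\\
&\le C\epsilon\,2^{k_0/2}\|y\|+C\epsilon\sum_{k\ge k_0}2^{k/2}\|y-y_k\|\\
&\le C(a+\epsilon\sqrt u)\|y\|+C\epsilon\,w(\mathcal W).
\end{aligned}
$$

Insert (7) and take $y=QV_xc'$. ∎

### 3.3 Proof of Proposition 3.2 and Theorem 3.1

*Proof of Proposition 3.2.* Let $J\ge1$ be the least integer with $m\epsilon_J^2\le1$, so that $J\le C\log2m$. We attach a projection to every node of depth $1,\dots,J$ in the tree of Lemma 3.3.

Let $\omega_1,\dots,\omega_i$ be the path leading to such a node. Let $E_j$ be the span of the left singular vectors of $A(\omega_j)$ with singular value greater than $2\epsilon_j$. Let $P_i$ be the orthogonal projection onto $E_1+\dots+E_i$, and $P_0=0$. Put

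$$Q(\omega_i)=P_i-P_{i-1}\quad(i<J),\qquad Q(\omega_J)=I-P_{J-1}.$$

These projections depend only on the node. Along any path of length $J$ they are mutually orthogonal and sum to the identity.

Fix $x\in B_s$, take its branch, and write $Q_i=Q(\omega_i)$, $r_i=\operatorname{rank}Q_i$ and $\ell_i=\ell(\omega_i)$. By (4),

$$\|(I-P_i)V_x\|\le\|(I-P_i)A(\omega_i)\|+\epsilon_i\le3\epsilon_i .$$

This bound also holds for $i=0$. Since $Q_i\le I-P_{i-1}$, we obtain

$$\|Q_iV_x\|\le12\,\epsilon_i,\qquad1\le i\le J.\tag{8}$$

For $i<J$ we have $r_i\le\dim E_i$. By (4) and Weyl's inequality, $\dim E_i$ is at most the number of singular values of $V_x$ exceeding $\epsilon_i$. A singular value $\sigma$ therefore contributes at most $\sum_{\epsilon_i<\sigma}\epsilon_i^2\le2\sigma^2$ to $\sum_{i<J}\epsilon_i^2r_i$. Also $\epsilon_J^2r_J\le1$. Thus

$$\sum_{i=1}^J\epsilon_i^2r_i\le2\|V_x\|_{HS}^2+1.\tag{9}$$

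Now let $u\ge1$. For every node $\omega$ of depth $i\in\{1,\dots,J\}$, apply Lemma 3.4 with the projection $Q(\omega)$, the bound $12\epsilon_i$, and $u+\ell(\omega)$ in place of $u$. Since $\sum e^{-\ell(\omega)}\le1$, all conclusions hold together with probability at least $1-2e^{-u}$.

On this event, (8) and the Cauchy–Schwarz inequality give, for every $x\in B_s$,

$$
\begin{aligned}
|\langle V_xc,V_xc'\rangle|&\le\sum_{i=1}^J|\langle Q_iV_xc,Q_iV_xc'\rangle|\\
&\le C\sum_{i=1}^J\big(a+\epsilon_i\sqrt{u+\ell_i}\big)\big(\|Q_iV_xc'\|+\epsilon_i\sqrt{r_i}\big)\\
&\le C\Big(Ja^2+u+\sum_i\epsilon_i^2\ell_i\Big)^{1/2}\Big(\|V_xc'\|^2+\sum_i\epsilon_i^2r_i\Big)^{1/2}.
\end{aligned}
$$

By (4), the first factor is at most $C(\Gamma+\sqrt u)$. By (9), the second is at most $C(\|V_xc'\|+\|V_x\|_{HS}+1)$.

Hence $\mathbb P\big(Y>C(\Gamma+\sqrt u)\big)\le2e^{-u}$ for all $u\ge1$. Integrating this tail bound proves the proposition. ∎

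*Proof of Theorem 3.1.* Use the notation of Lemma 2.2 for $\mathcal V=\{V_x:x\in\mathcal T\}$, and put $\Lambda=\Gamma+\sqrt u\ge1$. Since $\|V_xc'\|\le R+Z(c')^{1/2}$, Proposition 3.2 and Hölder's inequality give

$$\|Z'(c,c')\|_{L^u}\le\|Y\|_{L^{2u}}\,\big\|2R+1+Z(c')^{1/2}\big\|_{L^{2u}}\le C\Lambda\Big(R+1+\|Z(c)\|_{L^u}^{1/2}\Big).\tag{10}$$

All these moments are finite because $\|V_x\|\le1$.

For Gaussian $c$, Lemma 2.2 and (10) form a quadratic inequality for $\|Z(\gamma)\|_{L^u}^{1/2}$. It yields $\|Z(\gamma)\|_{L^u}\le C\Lambda(R+\Lambda)$. By (10), $\|Z'(\gamma,\gamma')\|_{L^u}$ obeys the same bound.

For general $c$, Lemma 2.2 and (10) now give

$$\|Z(c)\|_{L^u}\le C\Lambda\Big(R+\Lambda+\|Z(c)\|_{L^u}^{1/2}\Big),$$

and the theorem follows in the same way. ∎

### 3.4 Restricted isometries

**Corollary 3.5.** *Suppose in addition that the $U_\lambda$ are orthogonal in the Hilbert–Schmidt inner product and that $\|U_\lambda\|_{HS}^2=m$. Let $c$ be admissible, and let $\Phi$ have the columns $m^{-1/2}U_\lambda c$. If $0<\delta<1$, $u\ge1$ and*

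$$m\ge C\delta^{-2}s\big(\log(2m)\log(eN/s)+u\big),$$

*then $\delta_s(\Phi)\le\delta$ with probability at least $1-e^{-u}$.*

*Proof.* The $s$-sparse vectors of norm $s^{-1/2}$ form a set $\mathcal T\subseteq B_s$, and $\|V_x\|_{HS}^2=m/s$ on $\mathcal T$. The supremum in Theorem 3.1 equals $\frac ms\delta_s(\Phi)$. With $\beta=s(\Gamma^2+u)/m$, the theorem gives $\|\delta_s(\Phi)\|_{L^u}\le C(\sqrt\beta+\beta)$. Apply (1). ∎

**Example 3.6.** Fix a set $\Omega\subseteq\mathbb Z_N$ with $m$ elements. Let $U_\lambda$ be the cyclic shift by $\lambda$ followed by restriction to $\Omega$. The hypotheses of Corollary 3.5 hold, and $\Phi$ is the partial circulant matrix with generator $c$ and rows $\Omega$.

**Corollary 3.7.** *Let $\psi_1,\dots,\psi_N$ be orthonormal functions on a probability space, with $|\psi_\lambda|\le K$. Let $t_1,\dots,t_m$ be independent samples, and $\Phi=m^{-1/2}(\psi_\lambda(t_j))_{j,\lambda}$. If $0<\delta<1$, $u\ge1$ and*

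$$m\ge C\delta^{-2}K^2s\big(\log(2m)\log(eN/s)+u\big),$$

*then $\delta_s(\Phi)\le\delta$ with probability at least $1-e^{-u}$.*

*Proof.* Write $\delta_s=\delta_s(\Phi)$, and take $\mathcal T$ as in the previous proof. Put $U_\lambda=K^{-1}\operatorname{diag}(\psi_\lambda(t_j))_j$. Let $c,c'$ be vectors of random signs, independent of each other and of the samples. The products $c_jc_j'$ are again independent signs, so symmetrization gives

$$\|\delta_s\|_{L^u}\le\frac{2K^2s}m\Big\|\sup_{x\in\mathcal T}|\langle V_xc,V_xc'\rangle|\Big\|_{L^u}.$$

For $x\in\mathcal T$ we have $\|V_xc'\|^2=\|V_x\|_{HS}^2\le m(1+\delta_s)/(K^2s)$. Apply Proposition 3.2 conditionally on the samples. With $\beta=K^2s(\Gamma^2+u)/m$, we get

$$\|\delta_s\|_{L^u}\le C\sqrt\beta\,\big(1+\|\delta_s\|_{L^u}\big)^{1/2}+C\beta.$$

Hence $\|\delta_s\|_{L^u}\le C(\sqrt\beta+\beta)$, and (1) applies. ∎

## 4 Necessary and sufficient conditions for sampling with unknown support

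Let $G$ be an abelian group of order $n\ge2$, and let $\Phi_c$ be the Gabor matrix defined in Section 1.

**Theorem 4.1.** *Let $c\in\mathbb C^G$ be admissible, $0<\delta<1$ and $u\ge1$. If*

$$n\ge C\delta^{-2}s\,(\log^2n+u),$$

*then $\delta_s(\Phi_c)\le\delta$ with probability at least $1-e^{-u}$.*

*Proof.* The $n^2$ operators $\pi(k,\xi)$ are unitary and orthogonal in the Hilbert–Schmidt inner product. Apply Corollary 3.5 with $m=n$ and $N=n^2$. ∎

The choice $u=\max\{1,\log^2n\}$ gives part 1 of Theorem 1.3. The next theorem contains part 2.

**Theorem 4.2.** *Let $c$ be standard complex Gaussian. There is an absolute constant $C_0$ such that, in each of the following cases, $\delta_s(\Phi_c)\ge1$ with probability tending to one as $n\to\infty$:*

1. *$G=\mathbb Z_2^d$ and $s\ge C_0\,n/\log^2n$;*
2. *$G$ is arbitrary and $s\ge C_0\,n/(\log n\,\log\log n)$.*

Part 1 shows that $\Gamma^2$ has the right order in Theorem 3.1. Part 2 shows that, in every group, Gaussian windows fall short of the order $n/\log n$ attained by unstructured Gaussian matrices of the same size.

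### 4.1 Proof of Theorem 4.2

Since $\delta_s$ increases with $s$, we may take $s$ to be the least integer allowed. Then $s\le n$ for large $n$. In each case we find an $s$-sparse unit vector $x$ with $\|\Phi_cx\|^2\ge2$. As before, $V_x=\sum x_{k,\xi}\,\pi(k,\xi)$.

*Part 1.* As in [BLLMR23], the obstruction is the large number of subspaces over the field with two elements. For a symmetric $d\times d$ matrix $S$ over this field with zero diagonal, put

$$q_S(j)=\sum_{\alpha<\beta}S_{\alpha\beta}\,j_\alpha j_\beta,\qquad v_S(j)=n^{-1/2}(-1)^{q_S(j)}.$$

We have $q_S(j+k)=q_S(j)+q_S(k)+j\cdot Sk$. With $\xi_k(j)=(-1)^{j\cdot Sk}$, it follows that

$$\pi(k,\xi_k)\,v_S=(-1)^{q_S(k)}v_S,\qquad k\in G.$$

Choose $s$ of the pairs $(k,\xi_k)$. Let $x$ equal $s^{-1/2}(-1)^{q_S(k)}$ on these pairs and zero elsewhere. Then $V_x^*v_S=\sqrt s\,v_S$, and therefore

$$\|\Phi_cx\|^2\ge\frac1n|\langle V_xc,v_S\rangle|^2=\frac sn|\langle c,v_S\rangle|^2.\tag{11}$$

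If $S\ne S'$, the alternating matrix $S+S'$ has rank at least two. Expanding the square gives

$$|\langle v_S,v_{S'}\rangle|^2\le2^{-\operatorname{rank}(S+S')}\le\tfrac14.$$

Thus the $2^{d(d-1)/2}$ unit vectors $v_S$ have mutual distances at least one. By Sudakov's inequality and Gaussian concentration [LT91], there is an absolute constant $c_1>0$ such that $\max_S|\langle c,v_S\rangle|\ge c_1\log n$ with probability tending to one. By (11), any $C_0\ge2/c_1^2$ suffices.

*Part 2.* Let $r=\lfloor\log_{13}(n/s)\rfloor$. For large $n$ we have $\frac13\log\log n\le r\le\log n$. Each event $|c_j|^2\ge\frac12\log n$ has probability $n^{-1/2}$. So, with probability tending to one, this event occurs at $r$ distinct points $j_1,\dots,j_r$.

Divide the unit circle into $13$ equal arcs, each shorter than $\frac12$. Some set of at least $n13^{-r}\ge s$ characters takes values in the same arcs at $j_1,\dots,j_r$. Dividing by one of them, we obtain $s$ characters $\xi$ with $|\xi(j_\alpha)-1|\le\frac12$ for all $\alpha$.

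Let $x$ equal $s^{-1/2}$ on the corresponding pairs $(0,\xi)$ and zero elsewhere. Then $|V_xc(j_\alpha)|\ge\frac12\sqrt s\,|c_{j_\alpha}|$ for each $\alpha$, and

$$\|\Phi_cx\|^2\ge\frac{s\,r\log n}{8n}\ge\frac{C_0}{24}.$$

Any $C_0\ge48$ suffices. ∎

### 4.2 From Gabor matrices to operators

Let $G=\mathbb Z_L^d$ and $n=L^d$. The box $[0,L)^d\times[0,1)^d\subseteq\mathbb R^{2d}$ is the union of the $n^2$ cells

$$\big([0,1)^d+k\big)\times\big([0,\tfrac1L)^d+\tfrac lL\big),\qquad k,l\in\{0,\dots,L-1\}^d,$$

each of measure $1/n$. Extend $c\in\mathbb C^G$ periodically, and put $g=\sum_{j\in\mathbb Z^d}c_j\delta_j$. The following reduction is the usual one in operator sampling [PW06, PW16]. We include it with exact constants.

**Proposition 4.3.** *The least $\delta$ such that*

$$\big|\|Hg\|_{L^2}^2-\|H\|_{HS}^2\big|\le\delta\,\|H\|_{HS}^2$$

*for all $H\in OPW(M)$ and all unions $M$ of at most $s$ cells is $\delta_s(\Phi_c)$.*

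*Proof.* For $(t,\theta)\in[0,1)^d\times[0,\frac1L)^d$, define $x(t,\theta)\in\mathbb C^{n^2}$ by

$$x_{k,l}(t,\theta)=\eta_H\big(t+k,\theta+\tfrac lL\big)\,e^{2\pi i(\theta+l/L)\cdot t}.$$

Then $\|H\|_{HS}^2=\|\eta_H\|_{L^2}^2=\iint\|x(t,\theta)\|^2\,dt\,d\theta$. For $j\in\mathbb Z^d$ and almost every $t$,

$$
\begin{aligned}
Hg(t+j)&=\sum_kc_{j-k}\int\eta_H(t+k,\nu)\,e^{2\pi i\nu\cdot(t+j)}\,d\nu\\
&=\sqrt n\int_{[0,1/L)^d}\big(\Phi_c\,x(t,\theta)\big)(j\bmod L)\;e^{2\pi i\theta\cdot j}\,d\theta.
\end{aligned}
$$

Apply Parseval's identity in $\theta$ on each residue class of $j$ modulo $L$, and integrate over $t$. This gives

$$\|Hg\|_{L^2}^2=\iint\|\Phi_c\,x(t,\theta)\|^2\,dt\,d\theta.$$

If $M$ is a union of at most $s$ cells, then $x(t,\theta)$ is $s$-sparse almost everywhere. So $\delta=\delta_s(\Phi_c)$ works. Constant functions $x$ show that no smaller value does. ∎

A union of $s$ cells has measure $s/n$. Hence Theorem 4.1 and Proposition 4.3 prove Theorem 1.2, as well as its analogue in every dimension with $\log n$ in place of $\log L$ and the same constant $c_0$. By Theorem 4.2, for Gaussian weights the admissible measure $c_0\delta^2/\log^2n$ has the best order that holds uniformly in $L$ and $d$.

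**Remark 4.4.** The support does not have to be found first. The proof of Proposition 4.3 shows that $Hg$ determines $\Phi_c\,x(t,\theta)$ for almost every $(t,\theta)$. If $\delta_{2s}(\Phi_c)<4/\sqrt{41}$, basis pursuit recovers every $s$-sparse vector from its image. It is also stable under noise and under departures from sparsity [FR13, Theorem 6.12]. So $H$ can be reconstructed by convex minimization.

## 5 Outlook

Two questions remain open.

### Cyclic groups

Theorem 4.1 holds for every finite abelian group, but we have proved it optimal only for $\mathbb Z_2^d$. For $\mathbb Z_L$, the group relevant to signals on the line, our results place the threshold for Gaussian windows between constant multiples of

$$\frac L{\log^2L}\qquad\text{and}\qquad\frac L{\log L\,\log\log L}.$$

The lower bound in part 1 of Theorem 4.2 uses the abundance of subgroups, which cyclic groups lack. Any improvement for $\mathbb Z_L$ must use its arithmetic, since the hypotheses of Section 3 do not distinguish it from $\mathbb Z_2^d$.

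### Optimal windows

No $n\times n^2$ matrix has a small restricted isometry constant beyond sparsity of order $n/\log n$ [FR13, Corollary 10.8]. Theorem 4.2 shows that Gaussian windows miss this order, but it says nothing about specially chosen ones.

**Question 5.1.** Is there an absolute constant $c_2>0$ such that, for every $L$, some $c\in\mathbb C^L$ satisfies $\delta_s(\Phi_c)\le\frac12$ for all $s\le c_2L/\log L$?
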